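\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Fss}{\text{\rm F-ss}}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
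\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Local-global compatibility and Frobenius semisimplicity]{Local-global compatibility for $l=p$ without Frobenius semisimplification.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $l$-adic Galois representations of regular algebraic conjugate self-dual cuspidal automorphic representations of $GL_m$ over an imaginary CM field. At a given finite place, which may divide $l$, we prove that local-global compatibility holds with no Frobenius semisimplification for almost all representations of a given level. The proportion of exceptions in each weight is at most a constant divided by the distance of the weight from the walls. For elliptic modular forms of fixed level we prove, under a condition on $l$ and the level, that only $O(\log^*X)$ of the even weights up to $X$ contain any exception.
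\end{abstract}

\maketitle

\section*{Introduction.}

The aim of this paper is to remove the Frobenius semisimplification from local-global compatibility for almost all regular algebraic, conjugate self-dual, cuspidal automorphic representations $\Pi$ of a given level. Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT1} proved that
\[ \imath\WD(r_{l,\imath}(\Pi)|_{G_{F_v}})^{\Fss}\cong\rec(\Pi_v\otimes|\det|^{(1-m)/2}) \]
for $v|l$ when the weight of $\Pi$ is Shin-regular and $\Pi_v$ has an Iwahori-fixed vector. Their sequel \cite{BLGGT2} and Caraiani \cite{Ca2} removed these two hypotheses. More recent work relaxes self-duality \cite{AHTW} or regularity \cite{BP}. None of these results controls the unipotent part of Frobenius.

For a weight $a$, let $W_a$ be the corresponding representation of the compact unitary group $U(m)^{[F^+:\Q]}$, and let $g(a)=\min_{\tau,i}(a_{\tau,i}-a_{\tau,i+1}+1)$. We prove the following (see Theorem \ref{thm:count} and Corollary \ref{cor:main}).

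\begin{ithm}\label{thmA}
Let $m\geq2$, let $F$ be an imaginary CM field, $v$ a finite place of $F$ and $\fn$ a non-zero ideal of $\cO_F$. There is a constant $C$ with the following property. For every weight $a$, all but at most $C\dim W_a/g(a)$ of the regular algebraic, conjugate self-dual, cuspidal automorphic representations $\Pi$ of $GL_m(\A_F)$ of weight $a$ and conductor dividing $\fn$ satisfy
\[ \imath\WD(r_{l,\imath}(\Pi)|_{G_{F_v}})\cong\rec(\Pi_v\otimes|\det|^{(1-m)/2}) \]
for every prime $l$, including the prime below $v$, and every $\imath:\Qlbar\cong\C$. If $\fn$ is sufficiently divisible, the proportion of exceptions is $O(1/g(a))$.
\end{ithm}

For elliptic modular forms this bounds the number of exceptions in each weight by a constant. Using the $l$-adic Hodge theory at $l$ we show that this number is nearly always zero (see Theorem \ref{thm:modular}). Below, $\log^*X$ is the number of times that $\log$ must be applied to $X$ to reach a number at most $1$.

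\begin{ithm}\label{thmB}
Let $l\geq5$ be a prime, $N$ a positive integer prime to $l$ and $\varepsilon$ a character modulo $N$. Suppose either that $N$ is squarefree and $\varepsilon$ is trivial, or that $l>2q_0$ for some prime $q_0\equiv-1\bmod 4N$. Then, for all but $O(\log^*X)$ even weights $k\leq X$, every newform of weight $k$, level $N$ and character $\varepsilon$ has semisimple crystalline Frobenius at $l$.
\end{ithm}

The semisimplicity of Frobenius predicted by the Tate conjectures would mean that there are no exceptions in either theorem. We do not prove this. For modular forms of weight $2$ it is known, and in higher weight it is the problem discussed by Coleman and Edixhoven \cite{CoE}. Plancherel equidistribution \cite{Se,Sh,ST} gives Theorem \ref{thmA} with the bound $o(\dim W_a)$, and its effective forms give logarithmic savings in problems of this kind \cite{MS}.

We obtain a power saving from the Iwasawa algebra at an auxiliary prime, a method which goes back to Calegari--Emerton \cite{CE} and, for varying weight, to Marshall \cite{Ma}. The main step is Theorem \ref{thm:rank}, on the rank with which a matrix over the Iwasawa algebra acts on an algebraic representation. For $m=2$ this is essentially due to Fu \cite{Fu}, and we follow him in using the faithfulness theorem of Ardakov and Wadsley \cite{AW}. To treat every $m$, uniformly in the weight, we use Capelli determinants to produce equations for closures of nilpotent orbits; compare \cite{Os}. The proof of Theorem \ref{thmB} combines Theorem \ref{thmA} with the congruences of Berger--Li--Zhu \cite{BLZ} and with deformations which are locally induced at $l$, an idea taken from Calegari and Sardari \cite{CS}. We use Mok's classification for quasi-split unitary groups \cite{Mok}, and so share its reliance on the stabilization of the twisted trace formula.

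\subsection*{Notation and terminology.}

We normalize $\rec$, $\WD$ and $r_{l,\imath}(\Pi)$ as in \cite{BLGGT1}. In particular, at a place dividing $l$ the symbol $\WD$ denotes Fontaine's construction. The absolute Galois group of a field $M$ is written $G_M$. For an imaginary CM field $F$ we write $F^+$ for the maximal totally real subfield, $c$ for complex conjugation and $d$ for $[F^+:\Q]$. Parabolic induction is normalized, and square-integrable representations are unitary. The valuation $\val$ on $\Qlbar$ satisfies $\val(l)=1$. The letter $C$ denotes a positive constant which may change from line to line. Neither $C$ nor any implied constant depends on the weight.

\section{Automorphic Galois representations}

Let $F$ be an imaginary CM field and $m\geq2$. We abbreviate `regular algebraic, conjugate self-dual, cuspidal' to RACSDC. A \emph{weight} is a tuple of integers $a=(a_{\tau,i})$, indexed by $\tau:F\to\C$ and $1\leq i\leq m$, with
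\[ a_{\tau,1}\geq\dots\geq a_{\tau,m},\qquad a_{\tau,i}+a_{\tau c,m+1-i}=0. \]
A RACSDC representation has weight $a$ if its infinitesimal character is that of the dual of the algebraic representation of highest weight $a$. Fix a CM type $\Phi$ and let $W_a$ be the irreducible representation of $GL_m^\Phi$ of highest weight $(a_\tau)_{\tau\in\Phi}$. Let $\cA(a,\fn)$ be the set of RACSDC automorphic representations of $GL_m(\A_F)$ of weight $a$ and conductor dividing $\fn$.

For every such $\Pi$ and every finite place $v$, the representation $\Pi_v$ is tempered, and
\begin{equation}\label{eq:known}
\imath\WD(r_{l,\imath}(\Pi)|_{G_{F_v}})^{\Fss}\cong\rec(\Pi_v\otimes|\det|^{(1-m)/2})
\end{equation}
for all $l$ and $\imath$. In this generality these are Theorems 1.1 and 1.2 of \cite{Ca1} and Theorem 1.1 of \cite{Ca2}.

A tempered irreducible representation of $GL_m(F_v)$ has the form $\delta_1\boxplus\dots\boxplus\delta_t$ with each $\delta_i$ square-integrable. We call it \emph{singular} if $\delta_i\cong\delta_j$ for some $i\neq j$.

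\begin{lem}\label{lem:singular}
If $\Pi_v$ is tempered and not singular, then every Weil--Deligne representation with Frobenius semisimplification $\rec(\Pi_v\otimes|\det|^{(1-m)/2})$ is Frobenius semisimple.
\end{lem}

\begin{proof}
The unipotent part of Frobenius is an automorphism of the Frobenius semisimplification. It is therefore enough to show that $\bigoplus_i\rec(\delta_i)$ has endomorphism algebra $\C^t$. Each $\rec(\delta_i)$ is indecomposable and pure of weight $0$. The weights of geometric Frobenius have negative sum on each of its non-zero proper subobjects, and positive sum on each of its non-zero proper quotients. Considering the image, we see that a non-zero map $\rec(\delta_i)\to\rec(\delta_j)$ is an isomorphism. The lemma follows.
\end{proof}

Our main theorem bounds the number of representations to which the lemma does not apply.

\begin{thm}\label{thm:count}
\begin{enumerate}
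\item Given $v$ and $\fn$, there is a constant $C$ such that for all $a$
\[ \#\{\Pi\in\cA(a,\fn):\Pi_v\text{ is singular}\}\leq C\,\frac{\dim W_a}{g(a)}. \]
\item If $\fn$ is sufficiently divisible, there is a constant $C$ such that $\#\cA(a,\fn)\geq C^{-1}\dim W_a$ whenever $g(a)\geq C$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For all but $O(\dim W_a/g(a))$ of the $\Pi\in\cA(a,\fn)$ we have
\[ \imath\WD(r_{l,\imath}(\Pi)|_{G_{F_v}})\cong\rec(\Pi_v\otimes|\det|^{(1-m)/2}) \]
for all $l$ and $\imath$. If $\fn$ is sufficiently divisible, the number of exceptions is $O(\#\cA(a,\fn)/g(a))$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:count} with \eqref{eq:known} and Lemma \ref{lem:singular}.
\end{proof}

If $f$ is a newform of weight $k\geq2$, character $\varepsilon$ and level prime to $l$, its crystalline Frobenius has characteristic polynomial $X^2-a_l(f)X+\varepsilon(l)l^{k-1}$. Thus Theorem \ref{thmB} is a consequence of the following result.

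\begin{thm}\label{thm:modular}
Let $l\geq5$ be a prime, $N$ a positive integer prime to $l$ and $\varepsilon$ a character modulo $N$. Suppose that either
\begin{enumerate}
\item[(a)] $N$ is squarefree and $\varepsilon$ is trivial; or
\item[(b)] there is a prime $q_0\equiv-1\bmod4N$ with $l>2q_0$.
\end{enumerate}
Let $\cK$ be the set of even $k\geq2$ for which some newform $f$ of weight $k$, level $N$ and character $\varepsilon$ has $a_l(f)^2=4\varepsilon(l)l^{k-1}$. Then there are $\gamma>0$ and a finite set $\Sigma\subset\Z_l$ such that each $k\in\cK$ satisfies
\[ \val(k-\kappa)\geq\gamma k \]
for some $\kappa\in\Sigma$. In particular $\#\{k\in\cK:k\leq X\}=O(\log^*X)$.
\end{thm}

Sections \ref{sec:notation} to \ref{sec:proof} contain the proof of Theorem \ref{thm:count}, and Section \ref{sec:modular} that of Theorem \ref{thm:modular}.

\section{Notation and running assumptions}\label{sec:notation}

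Until the end of Section \ref{sec:proof} we keep the following data.
\begin{itemize}
\item $q>m$ is a prime which splits completely in $F$ and is not divisible by $v$. We fix an isomorphism $\overline{\Q}_q\cong\C$.
\item $K=\ker(SL_m(\Z_q)^d\to SL_m(\Z/q^2)^d)$ and $\Lambda=\Z_q[[K]]$.
\item $G/F^+$ is the quasi-split unitary group in $m$ variables attached to $F/F^+$. We identify $G(F^+\otimes\Q_q)$ with $GL_m(\Q_q)^d$, and view $W_a$ as a representation of the restriction of scalars of $G$ to $\Q$.
\item $U=\prod_wU_w$ is a compact open subgroup of $G(\A_{F^+}^\infty)$ whose component $U_q$ is the principal congruence subgroup of level $q^2$. Thus $U$ is neat, and $U_q=Z\times K$ with $Z=(1+q^2\Z_q)^d$ central.
\item $G_v$ is the group of points of $G$ at the place of $F^+$ below $v$, $U_v$ is the component of $U$ there, and $\cH$ is the complex Hecke algebra of $(G_v,U_v)$.
\end{itemize}

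We need the following consequences of Mok's classification (see Theorems 2.5.1 and 2.5.2 and Corollary 2.5.5 of \cite{Mok}).

\begin{enumerate}
\item[(M1)] At a finite place $w$ of $F^+$, each tempered irreducible representation $\pi_w$ of $G(F_w^+)$ has a tempered base change $\BC(\pi_w)$. The fibres of $\BC$ have bounded size. If $w$ is unramified in $F$, a non-empty fibre over an unramified representation has an unramified member. If $w$ splits, $\BC$ is given by $G(F_w^+)\cong GL_m(F_w^+)$. If $w$ does not split, a square-integrable representation of a Levi subgroup is $\delta_1\otimes\dots\otimes\delta_r\otimes\delta_0$, with $\delta_0$ on a smaller unitary group and the other $\delta_i$ on general linear groups. The constituents of its parabolic induction have base change
\[ \BC(\delta_0)\boxplus\delta_1\boxplus\delta_1^{c,\vee}\boxplus\dots\boxplus\delta_r\boxplus\delta_r^{c,\vee}, \]
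and $\BC(\delta_0)$ is a sum of pairwise distinct conjugate self-dual square-integrable representations.

\item[(M2)] Let $\Pi$ be RACSDC of weight $a$. Then each $\Pi_w$ is a base change. Choose $\pi_w$ with $\BC(\pi_w)=\Pi_w$, almost all unramified, and let $\pi_\infty$ be a discrete series representation with the infinitesimal character of $W_a^\vee$. Then $\pi=\pi_\infty\otimes\bigotimes'_w\pi_w$ occurs in the discrete spectrum with multiplicity one. It is cuspidal by \cite{Wal}.

\item[(M3)] Let $\pi$ be a discrete automorphic representation of $G$ with the infinitesimal character of $W_a^\vee$, and suppose that $g(a)\geq2$. Then every $\pi_w$ is tempered, and the $\BC(\pi_w)$ are the components of an isobaric sum of conjugate self-dual cuspidal representations $\Pi_i$. Indeed the condition $g(a)\geq2$ forces the Arthur $SL_2$ of $\pi$ to be trivial, and each $\Pi_i$ is a unitary twist of a RACSDC representation, hence tempered.
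\end{enumerate}

\section{Iwasawa algebras and algebraic representations}

For a dominant weight $\lambda$ of $SL_m^d$, let $V_\lambda$ be the irreducible algebraic representation over $\Q_q$ of highest weight $\lambda$. For a simple root $\alpha$ put $t_\alpha=\langle\lambda,\alpha^\vee\rangle+1$, and let $g(\lambda)=\min_\alpha t_\alpha$. The ring $\Lambda$ is a Noetherian domain, so a matrix $A$ over $\Lambda[1/q]$ has a rank $\rk(A)$ over the skew field of fractions of $\Lambda$. It also defines a map between powers of $V_\lambda$, whose rank over $\Q_q$ we denote by $\rank(A|V_\lambda)$.

\begin{thm}\label{thm:rank}
For each matrix $A$ over $\Lambda[1/q]$ we have
\[ \rank(A|V_\lambda)=\rk(A)\dim V_\lambda+O\!\left(\frac{\dim V_\lambda}{g(\lambda)}\right). \]
\end{thm}

Let $\fg=\mathfrak{sl}_m(\Z_q)^d$, with diagonal subalgebra $\mathfrak t$, and let $\cU$ be the $q$-adic completion of the enveloping algebra of $q\fg$. The ring $\cU/q$ is commutative. Sending $qY$ to $Y$ and using the trace form, we identify it with the ring of polynomial functions on $\mathfrak{sl}_m^d$ over $\F_q$. Since $K=\exp(q^2\fg)$, the exponential series defines a homomorphism $\Lambda\to\cU$, compatible with the actions of both rings on $V_\lambda$.

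For a linear form $\lambda:\mathfrak t\to\Z_q$, let $M_\lambda$ be the $q$-adic completion of the Verma module for $q\fg$ of highest weight $\lambda$. Ardakov and Wadsley prove that
\begin{equation}\label{eq:faithful}
\Lambda\text{ acts faithfully on every }M_\lambda
\end{equation}
(\cite[Theorem A]{AW}; the prime $q$ is odd and very good for $SL_m^d$).

For $1\leq k\leq m$ consider the rescaled Capelli determinant
\[ D_k(u)=\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\prod_{i=1}^k\bigl(qE_{\sigma(i),i}+(u-q(i-1))\delta_{\sigma(i),i}\bigr), \]
where the $E_{ij}$ are the elementary matrices. Its coefficients are central in the enveloping algebra of $q\,\mathfrak{gl}_k(\Z_q)$, and on a module of highest weight $\mu$ it acts by
\begin{equation}\label{eq:capelli}
\prod_{i=1}^k\bigl(u+q(\mu_i-i+1)\bigr)
\end{equation}
(see Section 7.1 of \cite{Mol}). Modulo $q$ it is the function $X\mapsto\det(u+X_{[k]})$, where $X_{[k]}$ is the upper left $k\times k$ corner of $X$.

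Project the coefficients of $1,u,\dots,u^{m-2}$ in $D_m(u)$ along $\mathfrak{gl}_m\to\mathfrak{sl}_m$, in each of the $d$ factors. This gives central elements $z_j\in\cU$. On a module of highest weight $\lambda$ they act by scalars $z_j(\lambda)\in q\Z_q$ which are polynomials in $\lambda$ over $\Z_q$. Their reductions generate the ideal of the nilpotent cone $\cN$, a geometrically integral variety of dimension $dm(m-1)$.

Let $B_\lambda$ be the image of $\cU$ in $\End(V_\lambda)$. It is a $\Z_q$-lattice in $\End(V_\lambda)$, and $\Bbar_\lambda=B_\lambda/qB_\lambda$ is a quotient of $\F_q[\cN]$.

\begin{lem}\label{lem:symbol}
Let $x\in\Lambda$ be non-zero. There is a finite set of non-zero elements of $\F_q[\cN]$ such that, for each dominant $\lambda$, some member $\varphi$ of this set satisfies
\[ \dim V_\lambda\cdot\dim\ker(x|V_\lambda)\leq\dim_{\F_q}\Bbar_\lambda/\varphi\Bbar_\lambda. \]
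\end{lem}

\begin{proof}
For $\lambda:\mathfrak t\to\Z_q$ let $\fa_\lambda\subset\cU$ be the ideal generated by the $z_j-z_j(\lambda)$. It kills $M_\lambda$, which is $q$-adically separated. By \eqref{eq:faithful} there is a largest $e$ with $x\in\fa_\lambda+q^e\cU$. Write $x\in\fa_\lambda+q^ey$. By maximality of $e$, the image $\varphi$ of $y$ in $\F_q[\cN]$ is non-zero. If $\lambda'\equiv\lambda\bmod q^{e+1}$, then $\fa_\lambda\subset\fa_{\lambda'}+q^{e+1}\cU$, so $x\in\fa_{\lambda'}+q^ey'$ with $y'\equiv y\bmod q$. As the set of all $\lambda$ is compact, finitely many pairs $(e,\varphi)$ suffice.

If $\lambda$ is dominant, $\fa_\lambda$ kills $V_\lambda$, so $x$ acts on $V_\lambda$ as $q^ey$. The left hand side of the inequality is the dimension of $\End(V_\lambda)/y\End(V_\lambda)$. This is the $\Z_q$-rank of $B_\lambda/yB_\lambda$, which is at most the dimension of the reduction of that module.
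\end{proof}

For a set $\Theta$ of simple roots, let $n_\Theta$ be the number of roots, of either sign, in the span of $\Theta$.

\begin{lem}\label{lem:nilpotent}
For each $\Theta$ there is an ideal $J_\Theta\subset\overline{\F}_q[\cN]$ of height at least $n_\Theta$, vanishing at $0$ and independent of $\lambda$, with the following property. If $t\geq1$ is an integer and $t_\alpha\leq t$ for all $\alpha\in\Theta$, then $J_\Theta^{Ct}$ maps to zero in $\Bbar_\lambda\otimes\overline{\F}_q$. Here the integer $C$ depends only on $m$ and $d$.
\end{lem}

\begin{proof}
We may treat the $d$ factors separately and add the resulting ideals. As a representation of one factor, $V_\lambda$ is isotypic. Extend the action to $\mathfrak{gl}_m$, with highest weight given by integers $\lambda_1\geq\dots\geq\lambda_m$. The scalar matrix $q$ acts by an element of $q\Z_q$, so $q\,\mathfrak{gl}_m(\Z_q)$ maps to $B_\lambda$ and this matrix maps to zero in $\Bbar_\lambda$. The set $\Theta$ divides $\{1,\dots,m\}$ into intervals, of lengths $n_1,n_2,\dots$ say. Put
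\[ s_k=\sum_b\max(0,n_b-(m-k)). \]
Let $J_\Theta$ be generated by the coefficients of $u^j$ in $\det(u+(hXh^{-1})_{[k]})$, for all $k$, all $j<s_k$ and all $h\in SL_m(\overline{\F}_q)$.

\emph{The height.} Let $X\in\cN$ be a zero of $J_\Theta$, with Jordan blocks of sizes $e_1\geq\dots\geq e_r$. A nilpotent Jordan block has non-zero adjugate. In a suitable basis the last diagonal entry of the adjugate is non-zero, so deleting the last row and column of the block leaves an invertible matrix. Do this to the $j$ largest blocks, where $j\leq r$. We obtain a corner of size $m-j$ of a conjugate of $X$ in which $0$ has algebraic multiplicity $\sum_{i>j}e_i$. Hence
\[ \sum_{i>j}e_i\geq s_{m-j}=\sum_b\max(0,n_b-j). \]
This also holds for $j>r$, because the right hand side is non-increasing in $j$. These inequalities say that the transpose of the partition $(e_i)$ dominates the partition formed by the $n_b$. So the orbit of $X$ has dimension at most $m^2-\sum n_b^2$. Its codimension in the nilpotent cone is at least $\sum(n_b^2-n_b)$, as required.

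\emph{The nilpotence.} Fix $k$, and write $s=s_k$ and $D_k(u)=\sum_{j=0}^kc_ju^j$. The highest weights $\mu$ of the restriction of $V_\lambda$ to $\mathfrak{gl}_k$ satisfy $\lambda_i\geq\mu_i\geq\lambda_{i+m-k}$. There are $s$ indices $i$ for which $i$ and $i+m-k$ lie in the same interval, and for each of them $\mu_i$ takes at most $mt$ values. We can therefore choose a set $I$ of $T=m^2t$ integers which, for every $\mu$, contains at least $s$ of the distinct integers $\mu_i-i+1$.

Let $P(u)=\prod_{w\in I}(u+qw)$. By \eqref{eq:capelli}, on each $\mathfrak{gl}_k$-isotypic component of $V_\lambda$ the polynomial $D_k(u)$ has at least $s$ roots in common with $P(u)$. Form the matrix of multiplication by $D_k(u)$ modulo $P(u)$ in the basis $1,\dots,u^{T-1}$. Its entries are $\Z_q$-linear combinations of the commuting elements $c_j$, and its minors of size greater than $T-s$ vanish in $B_\lambda$. Since $P\equiv u^T\bmod q$, it follows that
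\[ \Delta_j=\det(c_{j+a-b})_{0\leq a,b<T-j}\qquad(0\leq j<s) \]
vanish in $\Bbar_\lambda$. Here $c_i=0$ for $i<0$ and for $i>k$.

For the moment regard $c_0,\dots,c_k$ as independent variables, and give $c_i$ the weight $s-i$. Then $\Delta_j$ is homogeneous for both degree and weight, and contains $c_j^{T-j}$ with coefficient $1$. By convexity, every other monomial $c_{i_1}c_{i_2}\cdots$ in $\Delta_j$ has a strictly larger value of $\sum_\nu i_\nu^2$. So the process of using the $\Delta_j$ to eliminate factors $c_j^{T-j}$ from a monomial terminates. It ends with a combination of monomials of the original weight in which $c_0,\dots,c_{s-1}$ have exponents less than $T$. Such monomials have weight at most $s^2T$. Thus every monomial of larger weight lies in $(\Delta_0,\dots,\Delta_{s-1})$, and
\[ c_j^{s^2T+1}=0\quad\text{in }\Bbar_\lambda\qquad(0\leq j<s). \]
Conjugation by $SL_m(W(\overline{\F}_q))$ preserves $B_\lambda\otimes W(\overline{\F}_q)$, so the same holds for all the generators of $J_\Theta$. Finitely many of them, independent of $\lambda$, generate $J_\Theta$, and the lemma follows.
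\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
We first show that a non-zero $x\in\Lambda$ satisfies
\begin{equation}\label{eq:kernel}
\dim\ker(x|V_\lambda)\leq C\dim V_\lambda/g(\lambda).
\end{equation}
There are finitely many possibilities for the element $\varphi$ of Lemma \ref{lem:symbol} and for an ordering $\alpha_1,\dots,\alpha_r$ of the simple roots with $t_{\alpha_1}\leq\dots\leq t_{\alpha_r}$, so we may fix both. Write $t_j=t_{\alpha_j}$, $\Theta_j=\{\alpha_1,\dots,\alpha_j\}$ and $N_j=n_{\Theta_j}$. Then $N_0=0$, $N_1=2$ and $N_r=\dim\cN$.

Let $R$ be the local ring of $\cN_{\overline{\F}_q}$ at $0$. The homogeneous ideal $J_{\Theta_r}$ has $0$ as its only zero, so $\Bbar_\lambda\otimes\overline{\F}_q$ is a quotient of $R$. If $\varphi$ is a unit in $R$ there is nothing to prove. Otherwise, as $R$ is a domain, prime avoidance extends $y_1=\varphi$ to a system of parameters $y_1,\dots,y_{N_r}$, independent of $\lambda$, in which $y_i\in J_{\Theta_j}R$ whenever $i\geq2$ and $N_{j-1}<i\leq N_j$. For such $i$ the element $y_i^{Ct_j}$ vanishes in $\Bbar_\lambda\otimes\overline{\F}_q$. The length of $R/(y_1^{e_1},y_2^{e_2},\dots)$ is at most $\prod e_i$ times that of $R/(y_1,y_2,\dots)$, so
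\[ \dim\Bbar_\lambda/\varphi\Bbar_\lambda\leq C\,t_1^{-1}\prod_{j=1}^rt_j^{N_j-N_{j-1}}. \]
There are $(N_j-N_{j-1})/2$ positive roots in the span of $\Theta_j$ which involve $\alpha_j$, and each contributes a factor of at least $t_j$ to the numerator of Weyl's dimension formula. Hence the product above is at most $C(\dim V_\lambda)^2$. As $t_1=g(\lambda)$, Lemma \ref{lem:symbol} gives \eqref{eq:kernel}.

Now let $A$ have $n$ columns and rank $\rho$. Clearing denominators on the left and on the right, we find matrices $P,P'$ over $\Lambda$ with $PAP'=xI_\rho$ and $0\neq x\in\Lambda$. By \eqref{eq:kernel},
\[ \rank(A|V_\lambda)\geq\rho\dim V_\lambda-C\dim V_\lambda/g(\lambda). \]
There is also a matrix $A'$ over $\Lambda$ of rank $n-\rho$ with $AA'=0$. Then $\rank(A|V_\lambda)\leq n\dim V_\lambda-\rank(A'|V_\lambda)$, and the lower bound for $A'$ gives the upper bound for $A$.
\end{proof}

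\section{The singular locus in the tempered dual}\label{sec:tempered}

We identify irreducible representations of $G_v$ having a non-zero $U_v$-fixed vector with simple $\cH$-modules. A set of these is \emph{closed} if it is the set of simple modules killed by a two-sided ideal. It is \emph{constructible} if it is a finite Boolean combination of closed sets. Recall that $\cH$ is finite over its centre, which is a finitely generated $\C$-algebra \cite{Be}.

For a Levi subgroup $M$, let $X(M)$ be its complex torus of unramified characters. There is a finite set of pairs $(M,\delta)$, with $\delta$ square-integrable, such that the tempered simple $\cH$-modules are the constituents of the $\Ind(\delta\otimes\chi)^{U_v}$ with $\chi\in X(M)$ unitary. A tempered representation determines $(M,\delta\otimes\chi)$ up to conjugacy, and the Plancherel measure is absolutely continuous with respect to Haar measure on the unitary $\chi$. (See \cite{Wa}.)

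Let $Y_\delta\subset X(M)$ be the set of $\chi$ for which two of the essentially square-integrable summands in the formula of (M1) for the base change of $\delta\otimes\chi$ are isomorphic. In the split case these summands are just the factors of $\delta\otimes\chi$. Writing $\chi=(\chi_i)$, each possible coincidence confines one of
\[ \chi_i\chi_j^{\pm1}\ (i\neq j),\qquad\chi_i^2,\qquad\chi_i \]
to a finite set. So $Y_\delta$ is a proper Zariski closed subset of $X(M)$. Let $\cE$ be the set of constituents of the $\Ind(\delta\otimes\chi)^{U_v}$ with $\chi\in Y_\delta$ unitary. This is the set of tempered simple $\cH$-modules whose base change is singular at $v$. It has Plancherel measure zero and is stable under twisting by unitary unramified characters of $G_v$.

The smallest closed set containing $\cE$ can contain square-integrable representations. For this reason we work with constructible sets.

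\begin{lem}\label{lem:constructible}
There is a constructible set whose tempered members are exactly the elements of $\cE$.
\end{lem}

\begin{proof}
For a Zariski closed $Y\subset X(M)$, let $S(\delta,Y)$ be the set of simple subquotients of the $\Ind(\delta\otimes\chi)^{U_v}$ with $\chi\in Y$. We claim that it is closed. These modules are the fibres of an $\cH\otimes\C[Y]$-module $L$ which is finite free over $\C[Y]$ and finite over the centre of $\cH$. If $I$ is the annihilator of $L$, then $\cH/I$ embeds in a finite sum of copies of $L$. So every simple $\cH/I$-module is a subquotient of $L$. By the Artin--Rees lemma it is a subquotient of $L/\mathfrak m^eL$ for some maximal ideal $\mathfrak m$ of the centre, and hence of a fibre of $L$. This proves the claim.

Let $\|\pi\|$ be the length, for a Weyl-invariant inner product, of the real part of the supercuspidal support of $\pi$. Since $\delta$ has unitary central character, a subquotient $\pi$ of $\Ind(\delta\otimes\chi)$ satisfies $\|\pi\|^2=\|\delta\|^2+\|\operatorname{Re}\chi\|^2$. Put
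\[ S=\bigcup_{(M,\delta)}\Bigl(S(\delta,Y_\delta)\setminus\bigcup_{\|\delta'\|>\|\delta\|}S(\delta',X(M'))\Bigr). \]
An element of $\cE$ coming from $\delta$ has $\|\pi\|=\|\delta\|$, and so lies in the term indexed by $\delta$. Conversely let $\pi$ be a tempered member of that term, and a subquotient of $\Ind(\delta\otimes\chi)$ with $\chi\in Y_\delta$. Being tempered, $\pi$ belongs to $S(\delta',X(M'))$ for some $\delta'$ with $\|\delta'\|=\|\pi\|$. Hence $\|\pi\|\leq\|\delta\|$. Thus $\chi$ is unitary and $\pi\in\cE$.
\end{proof}

\section{Counting representations in cohomology}

Let $Y_U$ be the locally symmetric space of $G$ of level $U$, and put $H(a)=\bigoplus_iH^i(Y_U,W_a)$. The cuspidal cohomology $H_\cusp(a)$ is a semisimple $\cH$-submodule of $H(a)$. For a set $S$ of simple $\cH$-modules, let $N_a(S)$ be the dimension of the sum of the simple submodules of $H_\cusp(a)$ which belong to $S$.

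If $g(a)\geq2$ then $W_a$ has regular highest weight. In this case $H_\cusp(a)$ is equal to both the interior cohomology and the $L^2$-cohomology, and is concentrated in the middle degree, where only discrete series representations contribute (see \cite{LS}). By (M3) its simple submodules are tempered.

\begin{prop}\label{prop:error}
Let $a$ run over the weights with $g(a)\geq2$ and with fixed values of $\sum_ia_{\tau,i}$ for all $\tau$. For each constructible set $S$ there is a real number $\rho(S)$ such that
\[ N_a(S)=\rho(S)\dim W_a+O\!\left(\frac{\dim W_a}{g(a)}\right). \]
\end{prop}

\begin{proof}
We first check that
\begin{equation}\label{eq:boundary}
\dim H(a)/H_\cusp(a)\leq C\dim W_a/g(a).
\end{equation}
The quotient embeds in the cohomology of the Borel--Serre boundary. By Mayer--Vietoris it suffices to bound $H^*(\Gamma_P,W_a)$ for finitely many arithmetic subgroups $\Gamma_P$ of proper parabolic subgroups $P$. By the theorems of van Est and Kostant, the cohomology of the unipotent part of $\Gamma_P$ is a sum of boundedly many irreducible representations of the Levi quotient, with highest weights in the orbit of $a$ under the dot action. The numerator of Weyl's formula for each of them is a proper subproduct of the numerator for $W_a$, and each omitted factor is at least $g(a)$. The image of $\Gamma_P$ in the Levi quotient has a finite classifying space, so \eqref{eq:boundary} follows.

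By inclusion and exclusion we may suppose that $S$ is the closed set defined by an ideal $I$. Let $h_1,\dots,h_r$ generate $I$ as a left ideal. Then $N_a(S)$ is the dimension of the common kernel of the $h_i$ on $H_\cusp(a)$. By \eqref{eq:boundary} we may replace this by the kernel of $h=(h_i):H(a)\to H(a)^r$.

Using $\overline{\Q}_q\cong\C$, regard $W_a$ as the local system attached to a representation of $U_q$. A finite triangulation of the Borel--Serre compactification gives a bounded complex $C_\bullet$ of finite free $\Z[U_q]$-modules such that $\operatorname{Hom}_{U_q}(C_\bullet,W_a)$ computes $H(a)$. Each double coset at a place prime to $q$ acts through an endomorphism of $C_\bullet$ which does not depend on $a$ (see for instance Section 2.1 of \cite{Ha}). Thus $h$ comes from a map of complexes, and
\[ 2\rank(h)=(r+1)\dim H(a)-\dim H^*(\operatorname{Cone}(h)). \]
It follows that $\dim\ker h$ is a fixed rational linear combination of $\dim W_a$ and of the ranks on $W_a$ of finitely many fixed matrices over $\overline{\Q}_q[U_q]$, namely the differentials of these complexes.

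The group $Z$ acts on $W_a$ by a character independent of $a$, so we may take these matrices to have entries in $E[K]$ for a fixed finite extension $E/\Q_q$. The restriction of $W_a$ to $K$ is $V_\lambda\otimes\overline{\Q}_q$ for some $\lambda$ with $g(\lambda)=g(a)$. A basis of $E$ over $\Q_q$ turns each matrix into a larger matrix over $\Q_q[K]$, multiplying its rank by $[E:\Q_q]$. Now apply Theorem \ref{thm:rank}.
\end{proof}

The main term is given by Plancherel equidistribution, which we recall in the form that we need. Let $G_v^0$ be the intersection of the kernels of the unramified characters of $G_v$. It is all of $G_v$ unless $v$ is split over $F^+$. For $h\in\cH$ put
\[ \tau_a(h)=(\dim W_a)^{-1}\tr\bigl(h\cdot1_{G_v^0}\,\big|\,H_\cusp(a)\bigr), \]
where the product is pointwise. Equivalently, $\tau_a$ is the average of the normalized traces on the twists of $H_\cusp(a)$ by unitary unramified characters. There is a constant $c_U>0$ such that
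\begin{equation}\label{eq:limit}
\tau_a(h)\longrightarrow c_U\,h(1)\qquad\text{as }g(a)\to\infty.
\end{equation}
This is proved as in Section 5 of \cite{Sh}. Arthur's formula \cite[Theorem 6.1]{Ar} expresses the trace as a finite sum over pairs $(M,\gamma)$, with $M$ a Levi subgroup and $\gamma$ a rational element of $M$, of terms $\Phi_M(\gamma,W_a)$ with coefficients independent of $a$. These terms are $o(\dim W_a)$ unless $M=G$ and $\gamma$ is central, by Lemmas 6.10 and 6.11 of \cite{ST}. A central $\gamma$ which contributes is a unit of $F$ with $\gamma\gamma^c=1$, so a root of unity. It is congruent to $1$ modulo $q^2$, and is therefore $1$. The term for $\gamma=1$ gives \eqref{eq:limit}.

\begin{prop}\label{prop:singular}
For weights $a$ as in Proposition \ref{prop:error} we have $N_a(\cE)=O(\dim W_a/g(a))$.
\end{prop}

\begin{proof}
Let $S$ be the set of Lemma \ref{lem:constructible}. As $H_\cusp(a)$ is tempered, $N_a(\cE)=N_a(S)$. By Proposition \ref{prop:error} it is enough to show that $N_a(\cE)=o(\dim W_a)$ as $g(a)\to\infty$.

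Let $\overline{\cH}$ be the completion of $\cH$ for the supremum of the operator norms on tempered modules. The $\tau_a$ extend to positive functionals of bounded norm on this separable $C^*$-algebra. By \eqref{eq:limit} and the Plancherel formula they converge at every $h\in\overline{\cH}$ to $c_U\int\tr\pi(h)\,d\mu(\pi)$, where $\mu$ is the Plancherel measure.

Let $I\subset\overline{\cH}$ be the common kernel of the elements of $\cE$. The quotient $\overline{\cH}/I$ is a $C^*$-subalgebra of a product of algebras of continuous matrix-valued functions on the compact sets of unitary elements of the $Y_\delta$. Each of its irreducible representations therefore occurs in a fibre, and so belongs to $\cE$. Choose an approximate identity $(h_j)_{j\geq1}$ of $I$ with $0\leq h_j\leq1$. Then $\pi(h_j)\to1$ for every tempered $\pi\notin\cE$. As $\cE$ is stable under twisting, $N_a(\cE)/\dim W_a\leq\tau_a(1-h_j)$. Hence
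\[ \limsup_{g(a)\to\infty}\frac{N_a(\cE)}{\dim W_a}\leq c_U\int\tr\pi(1-h_j)\,d\mu(\pi). \]
The right hand side tends to $0$ as $j\to\infty$, by dominated convergence and because $\mu(\cE)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:proof}

We start with two reductions. First, let $e$ be twice the number of roots of unity in $F$. If $u\in\cO_F^\times$ then $u/u^c$ is a root of unity. So for any integers $b_\tau$ there is an everywhere unramified Hecke character $\psi$ of $F$ with infinity type $\prod_{\tau\in\Phi}(z_\tau/\overline z_\tau)^{b_\tau e/2}$. Twisting by $\psi/\psi^c$ preserves the RACSDC property, the conductor, singularity at $v$, $\dim W_a$ and $g(a)$. We may therefore assume that $0\leq\sum_ia_{\tau,i}<me$ for $\tau\in\Phi$, and then that these sums are fixed.

Second, a set of tempered representations $\pi_w$ of $G(F_w^+)$ has base changes of bounded conductor if and only if all its members have non-zero fixed vectors under a single compact open subgroup. If there is such a subgroup, the $\pi_w$ come from finitely many pairs $(M,\delta)$, and (M1) bounds the conductors. Conversely, if the conductors are bounded, the square-integrable summands of the $\BC(\pi_w)$ lie in finitely many orbits under unramified twisting. Each orbit has finitely many conjugate self-dual members. So by (M1) the $\pi_w$ come from finitely many pairs $(M,\delta)$. They then lie in finitely many Bernstein components, which gives the required subgroup.

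\emph{Proof of (1).} By the second reduction and (M2), we can choose $U$, depending on $\fn$ but not on $a$, such that each $\Pi\in\cA(a,\fn)$ is the base change of some $\pi$ contributing to $H_\cusp(a)$. Distinct $\Pi$ give distinct $\pi$, and if $\Pi_v$ is singular then the component of $\pi$ below $v$ belongs to $\cE$. The number to be bounded is thus at most $N_a(\cE)$. If $g(a)\geq2$ we apply Proposition \ref{prop:singular}. If $g(a)=1$ we use the trivial bound $\dim H(a)\leq C\dim W_a$.

\emph{Proof of (2).} This statement does not involve $v$, so we may take $v$ split over $F^+$. Choose $U$ such that some supercuspidal representation of $G_v$ has a non-zero $U_v$-fixed vector. Let $S$ be the set of its unramified twists, and let $h\in\cH$ be the corresponding central idempotent. Then $h(1)>0$ and $\tau_a(h)=N_a(S)/\dim W_a$. By \eqref{eq:limit} we have $N_a(S)\geq C^{-1}\dim W_a$ once $g(a)$ is large.

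Let $\pi$ contribute to $N_a(S)$. Its base change, given by (M3), is supercuspidal at $v$, and so is a RACSDC representation of weight $a$. By the second reduction its conductor divides an ideal $\fn_0$ depending only on $U$. Each $\Pi\in\cA(a,\fn_0)$ accounts for a subspace of $H_\cusp(a)$ of bounded dimension: the multiplicities are one, $\pi_w$ is determined by $\Pi_w$ wherever $U_w$ is hyperspecial, and at the remaining places both the packets and the spaces of fixed vectors have bounded size. This proves (2) for every $\fn$ divisible by $\fn_0$. \qed

\section{Proof of Theorem \ref{thm:modular}}\label{sec:modular}

For a newform $f$ of weight $k$ and character $\varepsilon$, and an embedding $j$ of its coefficient field in $\Qlbar$, let $\rho_{f,j}$ be the associated Galois representation. We normalize it to have determinant $j(\varepsilon)\epsilon_l^{k-1}$, where $\epsilon_l$ is the cyclotomic character. Let $\Q_{l^2}$ be the unramified quadratic extension of $\Q_l$, and let $\chi:G_{\Q_{l^2}}\to\Z_{l^2}^\times$ be the Lubin--Tate character for the uniformizer $l$. We will use the following results.

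\begin{enumerate}
\item[(i)] Suppose that $f$ has level prime to $l$ and that $\nu=\val(ja_l(f))-\lfloor(k-2)/(l-1)\rfloor$ is positive. Then there is an unramified character $\eta$, of order dividing twice that of $\varepsilon$, such that
\[ \val\Bigl(\tr\rho_{f,j}(\sigma)-\tr\bigl(\Ind_{G_{\Q_{l^2}}}^{G_{\Q_l}}\eta\chi^{k-1}\bigr)(\sigma)\Bigr)\geq\nu\qquad(\sigma\in G_{\Q_l}). \]
Indeed, Section 3 of \cite{BLZ} constructs a $(\varphi,\Gamma)$-module with coefficients in $\Z_l[[X]]$ whose specialization at $X=\alpha$, for $\val(\alpha)>0$, gives the crystalline representation of weight $k$ with Frobenius trace $l^{\lfloor(k-2)/(l-1)\rfloor}\alpha$ and Frobenius determinant $l^{k-1}$. The specializations at $\alpha$ and $0$ agree modulo $\alpha$, and the latter is induced. An unramified twist accounts for $\varepsilon(l)$.

\item[(ii)] For $l\geq5$, an odd, irreducible, finitely ramified representation $G_\Q\to GL_2(\Qlbar)$ which is de Rham at $l$ with distinct Hodge--Tate weights is a twist of the representation of a newform. This is Theorem 1.0.4 of \cite{Pan}, which completes work of Kisin, Emerton and others.

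\item[(iii)] Given a level and an odd prime $p$ not dividing it, only finitely many newforms of that level and of even weight have $a_p(f)=0$ and do not have complex multiplication \cite{CS}.

\item[(iv)] If $f$ has weight at least $2$ and complex multiplication by a field not contained in $\Q(\zeta_{l^\infty})$, then the Bloch--Kato Selmer group $H^1_f(\Q,\ad^0\rho_{f,j})$ vanishes \cite[Theorem 5.4]{NT}.
\end{enumerate}

Call a newform $f$ of level $N$ and even weight \emph{exceptional} if its Hecke polynomial at $l$ has a double root. Then $\val(ja_l(f))=(k-1)/2$ for every $j$. In particular $f$ does not have complex multiplication, since otherwise $ja_l(f)$ would be zero or a unit.

\subsection{Coefficient fields}

Choose an imaginary quadratic field $F$ ramified at a prime not dividing $N$, and a place $v|l$ of $F$. Fix an even character modulo $N$. The corresponding character of $\A^\times/\Q^\times\mathbb R^\times$ extends to a character $\mu$ of finite order of $\A_F^\times/F^\times\C^\times$. If $f$ has this character and $\pi_f$ is its unitary automorphic representation, then $\Pi=\BC_{F/\Q}(\pi_f)\otimes\mu^{-1}$ is RACSDC of bounded conductor. Its weight $a$ has $\dim W_a=g(a)=k-1$. The map $f\mapsto\Pi$ is injective by the choice of $F$, and $\Pi_v$ is singular if $f$ is exceptional.

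By Theorem \ref{thm:count}, the number of exceptional newforms of weight $k$ is bounded independently of $k$. They are permuted by the automorphisms of $\C$, so their coefficient fields have bounded degree. Consequently there is a finite extension $E/\Q_l$, with ring of integers $\cO$, containing the image of every $j$ for every exceptional $f$. We enlarge $E$ to contain $\Q_{l^2}$ and the values of the characters $\eta$ in (i).

\subsection{Locally induced deformations}

From now on $f$ is exceptional of character $\varepsilon$. Put $\beta=\frac12-\frac1{l-1}>0$. Then (i) applies with $\nu\geq\beta(k-1)$. Divide the pairs $(f,j)$ into classes according to
\begin{itemize}
\item the reduction of $\tr\rho_{f,j}$ modulo the maximal ideal of $\cO$;
\item the restrictions of $\tr\rho_{f,j}$ to the inertia groups at the primes dividing $N$;
\item the characters $j(\varepsilon)$ and $\eta$; and
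\item the least positive residue $k_0$ of $k-1$ modulo $l(l^2-1)$.
\end{itemize}
There are finitely many classes, by the Hermite--Minkowski theorem and because the conductor is bounded. Fix one of them.

Let $R$ be the universal deformation ring over $\cO$ of the residual pseudocharacter, with ramification allowed at the primes dividing $Nl$. It is a complete Noetherian local ring \cite{Ch}. Write $\mathbf t$ and $\mathbf d$ for the universal trace and determinant. If $\langle\,\cdot\,\rangle$ denotes projection to the units congruent to $1$ modulo $l$, then $\langle\chi\rangle^s=\exp(s\log\langle\chi\rangle)$ and $\langle\epsilon_l\rangle^s$ are characters with values in $\cO[[s]]^\times$. Let $J\subset R[[s]]$ be the ideal which imposes the given values of $\mathbf t$ on inertia at the primes dividing $N$, together with the equations
\[ \mathbf d=j(\varepsilon)\epsilon_l^{k_0}\langle\epsilon_l\rangle^s,\qquad\mathbf t|_{G_{\Q_l}}=\tr\Ind\bigl(\eta\chi^{k_0}\langle\chi\rangle^s\bigr). \]

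Let $\mathcal X$ be the compact space of continuous $\cO$-algebra maps $x:R[[s]]\to\cO$ with $x(s)\in l\Z_l$. A pair $(f,j)$ in our class defines a point $x_{f,j}\in\mathcal X$ with $x_{f,j}(s)=k-1-k_0$. By (i),
\begin{equation}\label{eq:close}
\val(x_{f,j}(y))\geq\beta(k-1)\qquad\text{for all }y\in J.
\end{equation}
In case (a) put $\theta=1$. In case (b) let $\theta\in R$ be the value of $\mathbf t$ at an arithmetic Frobenius at $q_0$, so that $x_{f,j}(\theta)=ja_{q_0}(f)$.

\begin{lem}\label{lem:induced}
If $z\in\mathcal X$ kills $J$, there are $u\in R[[s]]$ with $z(u)\neq0$ and $e\geq1$ such that $u\,(s-z(s))^e\,\theta\in J$.
\end{lem}

\begin{proof}
Put $A=(R[[s]]/J)[1/l]$. If the lemma fails, the support of the $A$-module $\theta A$ has an irreducible component $Y$ through $z$ on which $s$ is not constant. Then $s$ is not constant near $z$ on the associated rigid space. Restricting to a curve through $z$, we see that the values of $s$ at $\Qlbar$-points of $Y$ include a disc about $z(s)$. So there are infinitely many points $y$ of $Y$ at which $s$ takes distinct values in $l(l^2-1)\Z_{>0}$.

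Let $\rho_y$ be the semisimple representation of $G_\Q$ attached to such a point, and let $k'=k_0+1+y(s)$, an even integer. Then $\rho_y$ is odd, and $\rho_y|_{G_{\Q_l}}\cong\Ind(\eta\chi^{k'-1})$ is irreducible and crystalline with distinct Hodge--Tate weights. By (ii), $\rho_y$ comes from a newform $f_y$ of weight $k'$. We have $a_l(f_y)=0$, because $\rho_y|_{G_{\Q_l}}$ is induced from $\Q_{l^2}$. The conditions on inertia show that the level of $f_y$ is bounded and divides a power of $N$. By (iii), all but finitely many of the $f_y$ have complex multiplication.

In case (a) the forms $f_y$ have squarefree level and trivial character. Such forms never have complex multiplication, so we have a contradiction.

In case (b), suppose that $f_y$ has complex multiplication. The corresponding imaginary quadratic field is ramified only at primes dividing $N$. It therefore lies in $\Q(\zeta_{4N})$ and not in $\Q(\zeta_{l^\infty})$, and $q_0$ is inert in it. In particular $y(\theta)=0$. A tangent vector to $\Spec A/(s-y(s))$ at $y$ is a first order deformation of $\rho_y$ with constant determinant and with constant trace on $G_{\Q_l}$. As $\rho_y|_{G_{\Q_l}}$ is absolutely irreducible, its class in $H^1(\Q,\ad^0\rho_y)$ is trivial at $l$. At every other prime the local conditions $H^1_f$ and $H^1$ coincide, since $\ad^0\rho_y(1)$ has no local invariants by purity. By (iv) the tangent vector is zero.

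So the maximal ideal of the local ring $A_y$ is generated by $s-y(s)$. This ring has positive dimension, and is therefore a discrete valuation ring. It follows that $Y$ is a curve and that $A_y$ is the local ring of the reduced scheme $Y$ at $y$. The function $\theta$ vanishes at infinitely many points of $Y$, so it vanishes on $Y$ and is zero in $A_y$. This contradicts the fact that $y$ is in the support of $\theta A$.
\end{proof}

\subsection{End of the proof}

By compactness we can choose finitely many $z_i\in\mathcal X$ killing $J$ such that the elements $u_i$ given by Lemma \ref{lem:induced} and the ideal $J$ have no common zero in $\mathcal X$. The minimum of the valuations of the $u_i$ and of a finite set of generators of $J$ is then bounded above on $\mathcal X$. By \eqref{eq:close}, if $k$ is large there is an $i$ with $\val(x_{f,j}(u_i))\leq C$.

Let $\Sigma\subset\Z_l$ be the finite set of the numbers $k_0+1+z_i(s)$, for all $i$ and all classes. Combining the lemma with \eqref{eq:close}, we obtain constants $e$ and $C$ such that every pair $(f,j)$ of sufficiently large weight $k$ satisfies
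\begin{equation}\label{eq:final}
e\val(k-\kappa)+\val(x_{f,j}(\theta))\geq\beta k-C
\end{equation}
for some $\kappa\in\Sigma$. In case (a) this is the required inequality for all large $k$, with $\gamma=\beta/2e$.

In case (b) we have $l\geq7$, so $l^{2\beta}>l/2>q_0$. Choose $\gamma>0$ with $l^{\beta-e\gamma}>q_0^{1/2}$. Suppose that $f$ has large weight $k$ and that $\val(k-\kappa)<\gamma k$ for all $\kappa\in\Sigma$. By \eqref{eq:final}, $\val(ja_{q_0}(f))\geq(\beta-e\gamma)k-C$ for every $j$. On the other hand $a_{q_0}(f)$ is an algebraic integer whose complex absolute values are at most $2q_0^{(k-1)/2}$. Taking its norm to $\Q$ shows that $a_{q_0}(f)=0$ once $k$ is large enough. Since $f$ does not have complex multiplication, (iii) for the prime $q_0$ leaves only finitely many such $f$.

In both cases we add to $\Sigma$ the finitely many remaining elements of $\cK$. This proves the first assertion of the theorem. Finally, suppose that $k<k'$ in $\cK$ satisfy the inequality with the same $\kappa$. Then $\val(k'-k)\geq\gamma k$, and so $k'\geq l^{\gamma k}$. Each $\kappa\in\Sigma$ therefore accounts for $O(\log^*X)$ elements of $\cK$ up to $X$. \qed

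\end{document}
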